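# Strong Gaussian approximation of Gaussian-process posteriors, and adaptive credible bands at every smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a non-asymptotic Gaussian approximation for posteriors built from any Gaussian prior and a concave log-likelihood. A posterior draw can be coupled with a conjugate Gaussian one so that their difference is quadratically small in the supremum norm. We apply this to periodic Matérn priors in exponential-family regression and density estimation, in every dimension and at every positive smoothness. We obtain minimax sup-norm contraction. We also show that the ordinary credible band, tuned by marginal likelihood and not inflated, covers self-similar functions and has adaptive width. Finally, we find the exact threshold for Gaussian approximation in total variation. Below it, the posterior is asymptotically singular to every Gaussian measure and credible intervals for smooth averages can have zero coverage, yet credible bands remain valid.

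## 1. Introduction

Shang and Cheng [1] asked when a non-conjugate nonparametric posterior is approximately Gaussian, and whether its credible sets are confidence sets. Write $n$ for the sample size and $d$ for the effective dimension. The best previous results known to me are the following.

**Gaussian approximation.** In [1], total variation approximation is proved for one-dimensional exponential-family regression with smoothness above $1.866$. Spokoiny and Panov [2] treat generalized regression and log-density estimation when $d^3\ll n$.

Kasprzak, Giordano and Broderick [3] and Katsevich [4] reach $d^2\ll n$ in parametric models whose normalized third-derivative tensor has norm $O(n^{-1/2})$. The paper [4] also gives lower bounds for the Laplace approximation. Katsevich and Spokoiny [5] unify these bounds. In nonparametric regression, a bump function shows that this tensor norm is of order $(d/n)^{1/2}$, which leads back to $d^3\ll n$. Castillo and Nickl [6] prove Bernstein–von Mises theorems in weaker, multiscale topologies.

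**Supremum norm.** Yang, Bhattacharya and Pati [7] obtain rates and non-adaptive bands for Gaussian-process priors with Gaussian noise. Non-conjugate rates are known for wavelet series priors [8, 9].

**Adaptive coverage.** For Gaussian priors tuned by marginal likelihood, coverage is known under Gaussian noise after inflating the credible set [10, 11, 12]. Rousseau and Szabó [13] treat general models, using sieve priors and inflated balls.

**What is new.** Theorem 1 gives a Gaussian approximation in the supremum norm. For Matérn priors it needs only $d\le n/\log^4n$. Theorems 2, 3 and 5 deduce sup-norm rates and uninflated adaptive bands in non-conjugate models, with no minimal smoothness. Theorem 4 shows that, for skewed likelihoods, total variation approximation holds exactly when $d^2\ll n$. So the approach of [1–5] cannot reach these conclusions at low smoothness.

## 2. Results

Throughout, $\|\cdot\|$ is the supremum norm, and $\mathsf W_p$ is the Wasserstein distance for that norm.

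### 2.1 A general strong approximation

Let $\mathcal X$ be a compact metric space, $\omega$ a finite measure on it, and $f_*\in C(\mathcal X)$. Let $\Gamma$ be a Gaussian measure on $C(\mathcal X)$ with mean $m$ and covariance function $\Sigma$.

Let $r(x,t)$ be defined on $\operatorname{supp}\omega\times\mathbb R$, with primes denoting derivatives in $t$. Assume that $r''$ is jointly continuous and, for some $\kappa\ge1$,
$$r(x,0)=r'(x,0)=0,\qquad |r''(x,t)|\le\kappa|t|\quad(|t|\le1).$$
Consider a **log-concave** probability measure
$$\mu(df)\propto e^{-R(f)}\,\Gamma(df),\qquad R(f)=\int r\big(x,(f-f_*)(x)\big)\,\omega(dx).\tag{1}$$

Every posterior with a Gaussian prior and log-likelihood $\sum_i l_i(f(x_i))$, where $l_i\in C^3$ and $l_i''<0$, has this form. Take $\omega=-\sum_i l_i''(f_*(x_i))\delta_{x_i}$. Then let $\Gamma$ be the conjugate posterior obtained by expanding the log-likelihood to second order at $f_*$.

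**Theorem 1.** Let $p\ge1$, and put
$$\Lambda=\max\Big\{1,\ \sup_x\int|\Sigma(x,y)|\,\omega(dy)\Big\},\qquad \delta=\big(E_\Gamma\|f-f_*\|^{2p}\big)^{1/(2p)}.$$
If $\kappa\Lambda\delta\le1/100$, then
$$\mathsf W_p(\mu,\Gamma)\le200\,\kappa\Lambda\,\delta^2 .$$

Both $\Lambda$ and $\delta$ are computed in the conjugate model. No contraction result for $\mu$ is assumed.

### 2.2 Matérn priors

Let $\mathcal X=\mathbb R^D/\mathbb Z^D$. We observe independent $Y_i$ with densities $\exp\{yf_0(x_i)-A(f_0(x_i))\}$ relative to a base measure. As in [1], $A$ is finite on $\mathbb R$ and $A''>0$. This covers Gaussian, logistic, binomial and Poisson regression. Write $\ell_n$ for the log-likelihood.

Fix $L\ge1$ and put $t_n=(\log^2n/n)^{1/D}$. We assume:

> **(D)** Every cube of side $t\in[t_n,1]$ contains between $nt^D/L$ and $Lnt^D$ design points.

For suitable $L$, this holds for regular grids. By Chernoff's bound, it also holds with probability tending to one for i.i.d. designs with density bounded above and below.

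Let $\mathcal F_\beta$ be the ball of radius $L$ in the Hölder–Zygmund space $B^\beta_{\infty,\infty}$. Its self-similar subset is
$$\mathcal S_\beta=\Big\{f\in\mathcal F_\beta:\ \sum_{|k|>J}|\hat f(k)|^2\ge J^{-2\beta}/L\ \text{ for all }J\ge L\Big\}.$$
Conditions of this type appear in [10]. Some restriction is needed for any adaptive band [14].

Fix $\alpha>0$ and set $s=\alpha+D/2$. The prior $\Pi_h$ is the centred Gaussian measure with squared Cameron–Martin norm
$$nh^{2s}\|u\|_{H^s}^2,\qquad \|u\|_{H^s}^2=\sum_k(1+4\pi^2|k|^2)^s|\hat u(k)|^2 .$$
This is the periodic Matérn process of smoothness $\alpha$, with amplitude parametrized by $h$. The unscaled process corresponds to $h=n^{-1/(2s)}$. Put
$$d=h^{-D},\qquad \sigma=\sqrt{d/n},\qquad \delta_h=h^\beta+\sigma\sqrt{\log n}.$$
Let $h_-=(\log^4n/n)^{1/D}$ and $h_+=1/\log n$. Let $H_n\subset[h_-,h_+]$ be any deterministic set with $n^{o(1)}$ elements. On this range $\sigma\le\log^{-2}n$.

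Let $\mu_h$ be the posterior, and $\Gamma_h$ the Gaussian measure in (1) with $f_*=f_0$. Let $\bar f_h$ and $\mathrm{sd}_h$ be the pointwise posterior mean and standard deviation. Fix $\gamma\in(0,1)$. The usual simultaneous credible band is
$$C_h=\{f:\ |f(x)-\bar f_h(x)|\le q_h\,\mathrm{sd}_h(x)\ \text{for all }x\},$$
where $q_h$ is the smallest number with $\mu_h(C_h)\ge1-\gamma$.

"With high probability" (w.h.p.) means with probability tending to one. In Theorems 2 and 3 this is uniform over the stated function class and over designs satisfying (D). Constants never depend on $n$ or $h$.

**Theorem 2.** Let $0<\beta<2s$ and $f_0\in\mathcal F_\beta$. There is $c_0>0$ such that w.h.p., simultaneously for all $h\in H_n$:

**(a)** $\mathsf W_2(\mu_h,\Gamma_h)\lesssim\delta_h^2$ and $E_{\mu_h}\|f-f_0\|^2\lesssim\delta_h^2$.

**(b)** If $h^\beta\le c_0\sigma\sqrt{\log n}$, then $f_0\in C_h$, and $C_h$ has width $O(\sigma\sqrt{\log n})$.

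Taking $h$ to be a small multiple of $(\log n/n)^{1/(2\beta+D)}$ gives contraction, and a covering band, at the minimax rate $(\log n/n)^{\beta/(2\beta+D)}$.

**Theorem 3 (adaptive bands without inflation).** Suppose that $H_n$ meets every interval $[h,2h]\subset[h_-,h_+]$. Let $\hat h\in H_n$ maximize $\log\int e^{\ell_n}d\Pi_h$ over $H_n$, up to an additive error of $\log n$. Then for every $0<\beta<s$,
$$\inf_{f_0\in\mathcal S_\beta}P_{f_0}\Big(f_0\in C_{\hat h}\ \text{ and }\ \operatorname{width}(C_{\hat h})\le Cn^{-\beta/(2\beta+D)}\sqrt{\log n}\Big)\to1 .$$

The procedure uses neither $\beta$ nor $L$. A posterior draw of $h$ under the uniform prior on $H_n$ satisfies the condition on $\hat h$ with probability at least $1-|H_n|/n$.

**Theorem 4 (the total variation threshold).** Fix $\beta>0$, $f_0\in\mathcal F_\beta$ and a sequence $h\in[h_-,h_+]$.

**(a)** W.h.p., the Laplace approximation $\tilde\Gamma_h$ satisfies
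$$\mathrm{TV}(\mu_h,\tilde\Gamma_h)\lesssim d/\sqrt n,\qquad \mathsf W_2(\mu_h,\tilde\Gamma_h)\lesssim\sigma^2\log n .$$

**(b)** Suppose $A'''\circ f_0\not\equiv0$. For each $\tau>0$ there is $c_\tau>0$ such that w.h.p.
$$\inf_{G\text{ Gaussian}}\mathrm{TV}(\mu_h,G)\ \ge\ \min\{1-\tau,\ c_\tau d^2/n\}-o(1).$$

**(c)** Take the unscaled prior with $\alpha<D/2$, and let $f_0\in C^\infty$. Let $\psi\ge0$ be smooth and nonzero, with $A'''\circ f_0$ of one strict sign on its support. Then the equal-tailed credible interval for $F(f)=n^{-1}\sum_i\psi(x_i)f(x_i)$ has coverage tending to $0$.

Consider the unscaled prior, with $A'''\circ f_0\not\equiv0$. The posterior is asymptotically Gaussian in total variation **if and only if $\alpha>D/2$**. For $\alpha<D/2$ its distance to the set of Gaussian measures tends to one. Nevertheless, by Theorem 2, its band covers every $f_0\in\mathcal F_\alpha$ w.h.p.

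**Theorem 5 (density estimation).** Let $X_1,\dots,X_n$ be i.i.d. with density $e^{f_0}$. Give the log-density the prior $f-\log\int e^f$, with $f\sim\Pi_h$. Then Theorems 2 and 3 hold for the posterior of the log-density. Here $\Gamma_h$ is defined in Section 8, and the Wasserstein bound becomes $\delta_h^2+n^{-1/2}$.

**Scope.** Theorems 2–5 concern periodic domains. The bands are conservative, since their coverage tends to one. The adaptive width exceeds the minimax rate by the factor $(\log n)^{D/(4\beta+2D)}$.

## 3. Proof of Theorem 1

We subtract an Ornstein–Uhlenbeck process from a Langevin diffusion, as Da Prato and Debussche do in stochastic quantization [15]. Langevin couplings in the supremum norm also appear in the sampling literature [16].

We use two known facts.

- *Bakry–Émery.* If $\nabla^2U\succeq\frac12I$, the law $P\propto e^{-U}$ satisfies $\operatorname{Var}_PF\le2E_P|\nabla F|^2$ and $\mathrm{KL}(P'\|P)\le E_{P'}|\nabla\log(dP'/dP)|^2$. Lipschitz functions are sub-Gaussian under $P$, and the Langevin diffusion converges in law to $P$.
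- *Lovász–Simonovits and Guédon* [17]. If $P$ is log-concave on $\mathbb R^k$ and $K$ is a symmetric convex body, then $1-P(tK)\le(1-P(K))^{(t+1)/2}$ for $t\ge1$.

Put $u=f-f_*$ and $N=\|u\|$. For $0<\rho<1$, define $r_\rho$ by $r_\rho(x,0)=r_\rho'(x,0)=0$ and
$$r_\rho''(x,t)=r''\big(x,\max\{-\rho,\min\{t,\rho\}\}\big).$$
Define $R_\rho$ and $\mu_\rho$ by (1), with $r_\rho$ in place of $r$.

**Lemma 1.** Let $48\delta\le\rho<1/(2\kappa\Lambda)$ and $\eta=(6\delta/\rho)^{2p}$. Then:

**(i)** $\mathsf W_p(\mu_\rho,\Gamma)\le\kappa\Lambda\delta^2$ and $\|N\|_{L^{2p}(\mu_\rho)}\le2\delta$.

**(ii)** $\mathrm{TV}(\mu_\rho,\Gamma)^2\le\kappa^2\Lambda\,E_\Gamma\int u^4d\omega$.

**(iii)** Each of $\mu(N>\rho)$, $\mu_\rho(N>\rho)$ and $\mathrm{TV}(\mu,\mu_\rho)$ is at most $\eta$. Also $\|N\|_{L^{2p}(\mu)}\le13\delta$.

*Proof of (i) and (ii).* First suppose that $\omega$ is supported on finitely many points $x_i$. Let $T$ be a linear isometry from $\mathbb R^k$ onto $\operatorname{span}\{\Sigma(\cdot,x_i)\}$, equipped with the Cameron–Martin norm of $\Gamma$. A draw from $\Gamma$ can be written
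$$f=m+Tz+g^\perp,\tag{2}$$
where $z$ is standard normal, and $g^\perp$ is independent of $z$ and vanishes at the $x_i$.

Thus $R_\rho$ depends only on $z$. Under $\mu_\rho$, only the law of $z$ changes. It becomes $P\propto e^{-U}$, with $U(z)=|z|^2/2+R_\rho(z)$. By the reproducing property,
$$T\nabla R_\rho=\int\Sigma(\cdot,y)\,r_\rho'(y,u(y))\,\omega(dy).\tag{3}$$
By Schur's test, $T:\mathbb R^k\to L^2(\omega)$ has squared norm at most $\Lambda$. Since $|r_\rho''|\le\kappa\rho$,
$$\|\nabla^2R_\rho\|_{\rm op}\le\kappa\Lambda\rho<\tfrac12.\tag{4}$$
Also $|\nabla R_\rho|^2\le\Lambda\int(\kappa u^2/2)^2d\omega$. The entropy bound above and Pinsker's inequality give (ii).

Now run
$$d\xi_t=-\xi_t\,dt+\sqrt2\,dB_t,\qquad dz_t=-\nabla U(z_t)\,dt+\sqrt2\,dB_t$$
with the same Brownian motion, from $z_0=\xi_0\sim N(0,I)$, independently of $g^\perp$. Put
$$u_t=m-f_*+T\xi_t+g^\perp,\qquad v_t=T(z_t-\xi_t).$$
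Then $f_*+u_t\sim\Gamma$ for all $t$, while $f_*+u_t+v_t$ converges in law to $\mu_\rho$. The noise cancels in $v_t$, so (3) gives
$$v_t=-\int_0^te^{-(t-t')}\int\Sigma(\cdot,y)\,r_\rho'\big(y,u_{t'}(y)+v_{t'}(y)\big)\,\omega(dy)\,dt'.$$
We have $|r_\rho'(y,a+b)|\le\kappa\min\{a^2/2,\rho|a|\}+\kappa\rho|b|$. Therefore
$$\|v_t\|\le\frac12\int_0^te^{-(t-t')}\Big(\min\{\kappa\Lambda\|u_{t'}\|^2,\|u_{t'}\|\}+\|v_{t'}\|\Big)dt'.$$
Apply Minkowski's inequality, take the supremum over a bounded time interval, and absorb the last term. This shows that $\|v_t\|$ has $L^p$ norm at most $\kappa\Lambda\delta^2$ and $L^{2p}$ norm at most $\delta$. Letting $t\to\infty$ proves (i).

For general $\omega$, partition its support into cells of vanishing diameter, and move the mass of each cell to one of its points. The corresponding constants $\Lambda$ converge. The functionals $R_\rho$ converge pointwise, and boundedly on each set $\{N\le t\}$. By (i), the approximating measures give mass at most $(2\delta/t)^{2p}$ to $\{N>t\}$. Hence they converge to $\mu_\rho$ in total variation, and (i) and (ii) pass to the limit.

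*Proof of (iii).* Markov's inequality gives $\mu_\rho(N>\rho/3)\le\eta\le1/64$. Put $q=\mu(N>\rho/3)<1$. Apply [17] to the values of $u$ on finite sets increasing to a dense set. This gives
$$\mu(N>t\rho/3)\le q^{(t+1)/2}\qquad(t\ge1).\tag{5}$$
In particular, $\mu(\rho/3<N\le\rho)\ge q(1-q)$. The measures $\mu$ and $\mu_\rho$ are proportional on $\{N\le\rho\}$, so
$$q\le\frac{\mu(\rho/3<N\le\rho)}{\mu(N\le\rho/3)}=\frac{\mu_\rho(\rho/3<N\le\rho)}{\mu_\rho(N\le\rho/3)}\le\frac\eta{1-\eta}.$$
Hence $\mu(N>\rho)\le q^2\le\eta$. Proportionality then gives $\mathrm{TV}(\mu,\mu_\rho)\le\eta$ and $\|N1_{N\le\rho}\|_{L^{2p}(\mu)}\le3\delta$.

Finally, $q\le e_0^{2p}$ with $e_0=12\delta/\rho\le1/4$. So (5) gives
$$\|N1_{N>\rho}\|_{L^{2p}(\mu)}\le\frac\rho3\sum_{j\ge4}j\,e_0^{j/2}\le\frac{10}3\rho e_0^2\le10\delta.\qquad\square$$

*Proof of Theorem 1.* Take $\rho=0.48/(\kappa\Lambda)$. Couple $\mu$ and $\mu_\rho$ so that they differ with probability at most $\eta$. Hölder's inequality gives
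$$\mathsf W_p(\mu,\mu_\rho)\le(13\delta+2\delta)\,\eta^{1/(2p)}=90\delta^2/\rho\le188\,\kappa\Lambda\delta^2 .$$
Adding the bound in (i) completes the proof. $\square$

## 4. The conjugate posterior

In the regression model, (1) holds with
$$\omega=n\nu=\sum_iA''(f_*(x_i))\delta_{x_i},\qquad r''(x,t)=\frac{A''(f_*(x)+t)}{A''(f_*(x))}-1 .$$
We only use uniformly bounded $f_*$. Then $\kappa\lesssim1$, and cubes of side $t\ge t_n$ have $\nu$-mass $\asymp t^D$. Define
$$a_h(u,v)=\int uv\,d\nu+h^{2s}\langle u,v\rangle_{H^s},\qquad \|u\|_h^2=\|u\|_{L^2}^2+h^{2s}\|u\|_{H^s}^2 .$$
Let $K_x=K(x,\cdot)$ be the reproducing kernel of $a_h$. The Cameron–Martin inner product of $\Gamma$ is $na_h$, so $\Sigma=K/n$. Put $\vartheta=\min(\alpha,1)/2$.

**Lemma 2.** For large $n$ and $h\in[h_-,1]$:

**(a)** $K(x,x)\asymp d$ and $a_h(K_x-K_y,K_x-K_y)\lesssim d\,(|x-y|/h)^{2\vartheta}$.

**(b)** $|K(x,y)|\lesssim d\,(1+|x-y|/h)^{-D}$ and $\int|K_x|\,(d\nu+dy)\lesssim1$. In particular, $\Lambda\lesssim1$.

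**(c)** If $h\le h_+$, then $c\le K(x,x)^{-1}\int K_x^2\,d\nu\le1-c$ for a constant $c>0$.

*Proof.* Partition the torus into congruent cubes $I$ of side in $[h,2h]$. Rescale, apply the Sobolev embedding on each cube, and sum. This gives
$$\sum_I\Big(\sup_I|u|^2+h^{2\vartheta}[u]_{\vartheta,I}^2\Big)\lesssim h^{-D}\|u\|_h^2,\tag{6}$$
where $[u]_{\vartheta,I}$ is the Hölder seminorm on $I$. Hence $\int u^2d\nu\lesssim\|u\|_h^2$ for $h\ge t_n$.

Conversely, subdivide each $I$ into cubes $I'$ of side in $[t_n,2t_n]$. Comparing the Lebesgue and $\nu$ averages on $I'$ gives
$$\int_{I'}u^2\lesssim\int_{I'}u^2d\nu+|I'|\,t_n^{2\vartheta}[u]_{\vartheta,I}^2 .$$
Summing yields $\|u\|_{L^2}^2\lesssim\int u^2d\nu+(t_n/h)^{2\vartheta}\|u\|_h^2$. So for a large constant $C_0$,
$$a_h(u,u)\asymp\|u\|_h^2\qquad(C_0t_n\le h\le1).\tag{7}$$
Note that $h_-/t_n\to\infty$.

(a) The two quantities are the squared $a_h$-norms of the functionals $u(x)$ and $u(x)-u(y)$. The upper bounds follow from (6) and (7). The lower bound follows by testing with a bump of width $h$.

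(b) We use a polynomial version of the Combes–Thomas commutator argument [18]. Let $\mathcal P=h^{2s}(1-\Delta)^s$ and $\mathcal Lu=\mathcal Pu+u\nu$, so that $\mathcal LK_x=\delta_x$. By (7), $\|u\|_h\lesssim\|\mathcal Lu\|_{h,*}$, where $\|\cdot\|_{h,*}$ is the dual norm.

Fix a coordinate $l$, and put
$$\phi(y)=h^{-1}\big(e^{2\pi i(y_l-x_l)}-1\big),\qquad \operatorname{ad}\mathcal L=\phi\mathcal L-\mathcal L\phi .$$
Multiplication by $\nu$ commutes with $\phi$. The symbol of $\mathcal P$ is $p(hk)$, where $p(\xi)=(h^2+4\pi^2|\xi|^2)^s$.

So for $j\ge1$, the operator $\operatorname{ad}^j\mathcal L$ is a Fourier multiplier followed by a frequency shift of $j$ steps. Up to a unimodular factor, its symbol is the $j$th difference quotient of $p$ with step $h$. For $j\le D<2s$ we have
$$|\partial_l^jp(\xi)|\lesssim(h^2+|\xi|^2)^{s-j/2}\lesssim1+|\xi|^{2s}.$$
Thus $\|(\operatorname{ad}^j\mathcal L)u\|_{h,*}\lesssim\|u\|_h$. Since $\phi(x)=0$,
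$$0=\phi^j\mathcal LK_x=\mathcal L(\phi^jK_x)+\sum_{i=1}^j\binom ji(\operatorname{ad}^i\mathcal L)(\phi^{j-i}K_x).$$
By induction, $\|\phi^DK_x\|_h\lesssim\|K_x\|_h\lesssim\sqrt d$. Apply (6) and sum over $l$ to obtain
$$\sum_I\sup_{y\in I}\,(1+|x-y|/h)^{2D}K(x,y)^2\lesssim d^2 .$$
This gives the pointwise bound. The integral bounds follow by Cauchy–Schwarz, because $\nu(I)+|I|\lesssim1/d$ and $\sum_I(1+\operatorname{dist}(x,I)/h)^{-2D}\lesssim1$.

(c) Call the ratio $V\in[0,1]$. For fixed $\theta>0$,
$$a_{\theta h}(K_x,K_x)=K(x,x)\{V+\theta^{2s}(1-V)\}.$$
Apply (6) and (7) at scale $\theta h$ to $K_x$, and use (a). This gives
$$1\lesssim\theta^{-D}V+\theta^{2\alpha}(1-V),$$
with a constant independent of $\theta$. A small fixed $\theta$ bounds $V$ below. A large fixed $\theta$ bounds $1-V$ below. $\square$

Write $\sigma_x^2=\Sigma(x,x)\asymp\sigma^2$. Part (a), Dudley's entropy bound and Gaussian concentration give
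$$\big(E_\Gamma\|f-m\|^4\big)^{1/4}\lesssim\sigma\sqrt{\log n}.\tag{8}$$

Now take $f_*=f_0$, and put $\varepsilon(u)=\sum_i\{Y_i-A'(f_0(x_i))\}u(x_i)$. Then
$$\ell_n(f_0+u)-\ell_n(f_0)=\varepsilon(u)-\tfrac12\int u^2d\omega-R(f_0+u).\tag{9}$$
The exponential-family form also gives, for $\|u\|\le1$,
$$\log Ee^{\varepsilon(u)}\le\tfrac12(1+\kappa\|u\|)\int u^2d\omega.\tag{10}$$
Let $Su(x)=\int K_xu\,d\nu$. The mean of $\Gamma_h$ satisfies
$$m-f_0=b+Z,\qquad b=Sf_0-f_0,\qquad Z(x)=\varepsilon(K_x)/n .$$

Let $f_t$ be a smooth Fourier truncation of $f_0\in\mathcal F_\beta$ at frequency $1/t$. The standard Littlewood–Paley estimates are
$$\|f_0-f_t\|\lesssim t^\beta,\qquad \|(1-\Delta)^{j/2}f_t\|\lesssim t^{\beta-j}\quad\text{for real }j>\beta.\tag{11}$$

**Lemma 3.** Let $0<\beta<2s$. Then $\|b\|\lesssim h^\beta$. Moreover, there is a sequence $e_n=n^{o(1)}$ such that w.h.p., for all $h\in H_n$,
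$$\sup_x|Z(x)|/\sigma_x\le\sqrt{(2-c)\log(de_n)}+o(1).$$

*Proof.* The reproducing property gives $f_h(x)-Sf_h(x)=\int K_x\,\mathcal Pf_h\,dy$. This is $O(h^\beta)$ by (11) and Lemma 2(b). Also $\|(I-S)(f_0-f_h)\|\lesssim h^\beta$. This bounds $b$.

Suppose that $na_h(u,u)\le1$ and $\int u^2d\omega\le V$, where $V\in\{1-c,1\}$. Then $\|u\|\lesssim\sigma$ by Lemma 2(a). Apply (10) to $\pm yu/V$. For $y=O(\sqrt{\log n})$ this gives
$$P(|\varepsilon(u)|>y)\le2\exp\{-(1-o(1))\,y^2/(2V)\}.\tag{12}$$

Take a coarse grid of mesh $h(\log n)^{-1/\vartheta}$ and a fine grid of mesh $hn^{-3/\vartheta}$. Put $e_n=|H_n|(\log n)^{1+D/\vartheta}$.

On the coarse grid, use (12) with $u=K_x/(n\sigma_x)$. By Lemma 2(c) we may take $V=1-c$. A union bound over grid points and $h\in H_n$ gives the claim there.

Between a fine-grid point and its nearest coarse-grid point, Lemma 2(a) and (12) with $V=1$ bound all increments of $Z$ by $O(\sigma/\sqrt{\log n})$ w.h.p.

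Finally, $\varepsilon$ has norm at most $n^2$ on $C(\mathcal X)$ w.h.p., and $\|K_x-K_y\|\lesssim d(|x-y|/h)^\vartheta$. So increments within a fine cell are $o(\sigma)$. Since $\sigma_x$ varies by $O(\sigma/\log n)$ within a coarse cell, the claim follows. $\square$

## 5. Proof of Theorem 2

By (8) and Lemma 3, w.h.p. $(E_{\Gamma_h}\|f-f_0\|^4)^{1/4}\lesssim\delta_h$ for all $h\in H_n$. Also $\delta_h\to0$ uniformly. Theorem 1 with $p=2$ proves (a).

For (b), take $c_0\le1$. The hypothesis on $h$ gives $\log d\asymp\log n$ and $\delta_h^2\lesssim\sigma^2\log n\le\sigma/\log n$. By (a),
$$\mathsf W_2(\mu_h,\Gamma_h)+\|\bar f_h-m\|+\sup_x|\mathrm{sd}_h(x)-\sigma_x|\lesssim\sigma/\log n.\tag{13}$$

Choose $d^{1-o(1)}$ points at mutual distances at least $h\log n$. By Lemma 2(b), their correlations under $\Gamma_h$ tend to zero uniformly. Slepian's comparison with an equicorrelated Gaussian vector gives
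$$\sup_x|f(x)-m(x)|/\sigma_x\ge(1-o(1))\sqrt{2\log d}$$
with $\Gamma_h$-probability tending to one. Together with (8) and (13), this yields
$$(1-o(1))\sqrt{2\log d}\le q_h\lesssim\sqrt{\log n}.$$
The upper bound controls the width. On the other hand, Lemma 3 and (13) give
$$\sup_x\frac{|\bar f_h(x)-f_0(x)|}{\mathrm{sd}_h(x)}\le(1+o(1))\sqrt{(2-c)\log d}+Cc_0\sqrt{\log n}.$$
For small $c_0$ this is less than $q_h$. $\square$

The gap between sampling and posterior variance used here was also exploited in [7], under Gaussian noise.

## 6. Proof of Theorem 3

Put $M(h)=\log\int e^{\ell_n(f)-\ell_n(f_0)}d\Pi_h$, $h_\beta=n^{-1/(2\beta+D)}$ and $d_\beta=h_\beta^{-D}=nh_\beta^{2\beta}$. Define
$$B(h)=n\min_u\Big\{\int(u-f_0)^2d\nu+h^{2s}\|u\|_{H^s}^2\Big\},\qquad Q=\varepsilon(Z)=na_h(Z,Z).$$
The minimizer is $Sf_0$, so $\int b^2d\omega\le B$.

**Step 1: $B(h)\asymp nh^{2\beta}$.** For the upper bound take $u=f_h$, and use (11) with $\beta<s$.

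For the lower bound take $u=Sf_0$ and $t=C_0t_n=o(h)$. Apply (7) at scale $t$ to $u-f_t$. With (11), this gives
$$\|u-f_0\|_{L^2}^2+h^{2s}\|u\|_{H^s}^2\lesssim B(h)/n+t^{2\beta}.$$
Minimizing coefficient by coefficient, the left side is at least $\frac12\sum_{|k|>1/h}|\hat f_0(k)|^2$. By self-similarity this is $\gtrsim h^{2\beta}$.

**Step 2: the Gaussian integral.** Let $M_G(h)$ be $M(h)$ with $R$ deleted from (9). Let $\lambda_j=\lambda_j(h)$ be the eigenvalues of $S$ on $L^2(\nu)$. Completing the square gives
$$-2M_G(h)=B-2\varepsilon(b)-Q-\sum_j\log(1-\lambda_j).\tag{14}$$
By Lemma 2,
$$EQ=\sum_j\lambda_j=\int K(x,x)\,d\nu\asymp d,\qquad \sum_j\lambda_j^2=\iint K^2\,d\nu\,d\nu\asymp d .$$
We have $\lambda_j(h)=\chi_j/(\chi_j+h^{2s})$, where $\chi_j$ are the eigenvalues of the unscaled Matérn kernel on $L^2(\nu)$. These satisfy $\sum_j\chi_j\lesssim1$. Therefore
$$-\sum_j\log(1-\lambda_j(h))=2s\int_h^\infty\sum_j\lambda_j(t)\,\frac{dt}t\lesssim\int_h^1t^{-D-1}dt+\int_1^\infty t^{-2s-1}dt\lesssim d .$$
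Since $-\log(1-\lambda)-\lambda\ge\lambda^2/2$, it follows that
$$\Theta(h):=\sum_j\{-\log(1-\lambda_j)-\lambda_j\}\asymp d.$$

The standardized errors are independent, with bounded fourth moments. Hence $\operatorname{Var}Q\lesssim\sum_j\lambda_j^2\lesssim d$ and $\operatorname{Var}\varepsilon(b)\le B$. By Chebyshev's inequality,
$$|Q-EQ|+|\varepsilon(b)|\le(d+B+d_\beta)/\log n\quad\text{for all }h\in H_n,$$
except on an event of probability $O(|H_n|\log^2n/d_\beta)=o(1)$.

**Step 3: the non-Gaussian correction.** We have $M-M_G=\log E_{\Gamma_h}e^{-R}$. Apply Lemma 1 with $p=2$ and $\rho=48\delta\lesssim\delta_h$, which tends to zero uniformly. Since
$$\mu_h(N\le\rho)\,E_{\Gamma_h}e^{-R}=\mu_\rho(N\le\rho)\,E_{\Gamma_h}e^{-R_\rho},$$
replacing $R$ by $R_\rho$ changes the logarithm by at most $1$. Moreover,
$$|R_\rho|\le\frac{\kappa\rho}2\int(f-f_0)^2d\omega\le\kappa\rho\Big(2B+2Q+\int(f-m)^2d\omega\Big).$$
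Under $\Gamma_h$, the last integral has the law of $\sum_j\lambda_j\xi_j^2$ with $\xi_j$ independent standard normal variables. Its moment generating function and Jensen's inequality give
$$|M-M_G|\lesssim1+\rho\,(B+Q+d).$$

**Step 4: conclusion.** W.h.p., uniformly on $H_n$,
$$-2M(h)=(1+o(1))\{B(h)+\Theta(h)\}+o(d_\beta),\qquad B(h)+\Theta(h)\asymp nh^{2\beta}+h^{-D}.$$
Compare $\hat h$ with a grid point in $[h_\beta,2h_\beta]$. This gives $n\hat h^{2\beta}+\hat h^{-D}\lesssim d_\beta$, so $\hat h\asymp h_\beta$. At such values $h^\beta\asymp\sigma$. Theorem 2(b), which holds simultaneously on $H_n$, finishes the proof. $\square$

## 7. Proof of Theorem 4

We may assume $\beta<2s$.

### (a) The Laplace approximation

Take $f_*=f_0$ and $\rho=1/(3\kappa\Lambda)$. By (3), the minimizer $z$ of $U$ satisfies
$$\|Tz\|\le\tfrac12(\|m-f_0\|+\|Tz\|).$$
So $\tilde f=m+Tz$ satisfies $\|\tilde f-f_0\|\lesssim\delta_h\to0$ w.h.p. The truncation is inactive near $\tilde f$. Hence $\tilde f$ is a critical point of the strictly concave penalized log-likelihood, that is, the posterior mode.

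Now take $f_*=\tilde f$. Then $\Gamma=\tilde\Gamma_h$ and $m=f_*$. Lemma 2 is deterministic, so it still applies, and (8) gives $\delta\lesssim\sigma\sqrt{\log n}$ for $p\le2$. Theorem 1 gives the Wasserstein bound. Lemma 1(ii) and (iii), with $p=1$ and $\rho=1/(3\kappa\Lambda)$, give
$$\mathrm{TV}(\mu_h,\tilde\Gamma_h)\lesssim\sqrt{n\sigma^4}+\sigma^2\log n\lesssim d/\sqrt n .$$

### (b) Distance to every Gaussian measure

Keep $f_*=\tilde f$, and take $\rho=\sigma^{2/3}$. Then $\delta/\rho\to0$, so $\mathrm{TV}(\mu_h,\mu_\rho)\to0$. The coordinate $z$ in (2) is an affine function of $(f(x_i))_i$. It therefore suffices to separate $P\propto e^{-U}$ from all Gaussian laws on $\mathbb R^k$. We do so by adding up the skewness in about $d$ directions.

**Directions.** Choose a ball on which $A'''\circ f_0$ has one sign and is bounded away from zero. Place in it $\asymp d$ disjointly supported translates $\psi_j$ of a smooth nonnegative bump of height $1$ and width $h$.

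The $a_h$-orthogonal projection of $\psi_j$ onto the range of $T$ has the same values at the design points. Its squared Cameron–Martin norm thus lies between $\int\psi_j^2d\omega$ and $na_h(\psi_j,\psi_j)$. Both are $\asymp\sigma^{-2}$. Normalizing gives unit vectors $v_j\in\mathbb R^k$ with
$$(Tv_j)(x_i)=c_j\psi_j(x_i),\qquad c_j\asymp\sigma .$$
Bound $\|\cdot\|_h$ by the analogous norm of integer order $\lceil s\rceil$, whose square is additive over disjoint supports. This gives
$$\Big|\sum_jt_jv_j\Big|^2\lesssim n\Big\|\sum_jt_jc_j\psi_j\Big\|_h^2\lesssim\sum_jt_j^2.\tag{15}$$

**Skewness.** Write $\partial_j$ for the derivative along $v_j$, and $E$ for expectation under $P$. Put
$$\zeta_j=\langle v_j,z-Ez\rangle,\qquad V_j=\partial_jR_\rho-E\partial_jR_\rho .$$
Since $E\partial_jU=0$, we have $\partial_jU=\zeta_j+V_j$. Integration by parts gives $E[\Phi(\zeta_j+V_j)]=E\partial_j\Phi$. Apply this successively to $\Phi=\zeta_j^2$, $\Phi=\zeta_jV_j$ and the Lipschitz function $\Phi=\partial_j^2R_\rho$. Combining the three identities,
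$$E\zeta_j^3=-E\partial_j^3R_\rho+E[V_j\,\partial_j^2R_\rho]+E[\zeta_jV_j^2].$$
By (4), $|\partial_j^2R_\rho|\lesssim\rho$, and $V_j$ is centred and $O(\rho)$-Lipschitz. So the last two terms are $O(\rho^2)=o(\sigma)$. Almost everywhere,
$$\partial_j^3R_\rho=c_j^3\sum_iA'''(f(x_i))\,1\{|f-\tilde f|(x_i)<\rho\}\,\psi_j(x_i)^3 .$$
The summands have one sign, and each indicator has probability at least $1/2$. Hence $|E\partial_j^3R_\rho|\gtrsim\sigma^3nh^D=\sigma$.

Let $\Psi=\sum_j\zeta_j^3$. Using (15) and the Poincaré inequality for the variance, we obtain
$$|E_P\Psi|\gtrsim d\sigma,\qquad \operatorname{Var}_P\Psi\lesssim\sum_jE\zeta_j^4\lesssim d.\tag{16}$$

**Comparison.** Let $G$ be Gaussian with $t=\mathrm{TV}(P,G)\le1-\tau$. Constants may now depend on $\tau$. Write
$$P=(1-t)P_0+tP',\qquad G=(1-t)P_0+tG'$$
with probability measures $P_0,P',G'$. The variance decomposition for a mixture gives, for every square-integrable $\Phi$,
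$$|E_P\Phi-E_G\Phi|\le\sqrt{t/(1-t)}\,\big(\mathrm{sd}_P\Phi+\mathrm{sd}_G\Phi\big).\tag{17}$$

Let $\Phi$ be a linear form of norm one. Its law under $P_0$ has density $\lesssim1/\mathrm{sd}_G\Phi$. A density bounded by $y$ has variance at least $1/(12y^2)$. Hence
$$\operatorname{Var}_G\Phi\lesssim\operatorname{Var}_{P_0}\Phi\lesssim\operatorname{Var}_P\Phi\le2 .$$
So $G$ has bounded covariance, and (17) gives $|E_Gz-E_Pz|\lesssim\sqrt t$. By the dual form of (15), $\sum_j(E_G\zeta_j)^2\lesssim t$.

Since $G$ is Gaussian,
$$E_G\zeta_j^3=(E_G\zeta_j)^3+3E_G\zeta_j\operatorname{Var}_G\zeta_j .$$
Thus $|E_G\Psi|\lesssim\sqrt{td}$. The Gaussian Poincaré inequality and (15) give $\operatorname{Var}_G\Psi\lesssim d$.

Now (16) and (17) yield $d\sigma\lesssim\sqrt{td}$. Equivalently, $t\gtrsim d\sigma^2=d^2/n$.

### (c) Failure for a smooth average

Here $nh^{2s}=1$ and $d/\sqrt n\to\infty$. Take $f_*=f_0$ and $\beta=\alpha$, so that $\delta\lesssim\sigma\sqrt{\log n}$. Let $\rho$ be a small constant. Then $\mathrm{TV}(\mu_h,\mu_\rho)\to0$.

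Put $\varphi=\psi/A''(f_0)\in C^\infty$, so that $nF(f)=\int\varphi f\,d\omega$. Gaussian integration by parts along $\varphi$, using (9) with $R_\rho$ in place of $R$, gives
$$nE_{\mu_\rho}[F(f)-F(f_0)]=\varepsilon(\varphi)-E_{\mu_\rho}\int f\,(1-\Delta)^s\varphi\,dx-E_{\mu_\rho}\int\varphi\,r_\rho'(x,u(x))\,d\omega .$$
(Related identities for posterior bias are used in [19].) The first term on the right is $O_P(\sqrt n)$, and the second is $O_P(1)$.

On the support of $\psi$, $r_\rho'(x,t)$ has a fixed sign and modulus $\gtrsim\min(t^2,\rho^2)$. Under $\Gamma_h$, $u(x)$ is normal with variance $\asymp\sigma^2$. Also $\mathsf W_2(\mu_\rho,\Gamma_h)=o(\sigma)$. Hence $E_{\mu_\rho}\min(u(x)^2,\rho^2)\gtrsim\sigma^2$, and the third term has modulus $\gtrsim n\sigma^2=d$.

By the Poincaré inequality, $\operatorname{Var}_{\mu_\rho}(nF)\le2\Lambda\int\varphi^2d\omega\lesssim n$. So both endpoints of the credible interval lie within $O(n^{-1/2})$ of $E_{\mu_\rho}F$. W.h.p. this point is at distance $\gtrsim d/n\gg n^{-1/2}$ from $F(f_0)$. $\square$

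## 8. Proof of Theorem 5

We use the classical Poisson form of the density likelihood (compare [20]). Let $\Pi_h^\flat$ be $\Pi_h$ with Lebesgue measure in place of the law of the constant Fourier mode. Put $\ell_n(f)=\sum_if(X_i)-n\int e^f$. The substitution $y=n\int e^{f+c}$ gives
$$\int_{\mathbb R}e^{\ell_n(f+c)}dc=n^{-n}\prod_i\frac{e^{f(X_i)}}{\int e^f}\ \int_0^\infty y^{n-1}e^{-y}dy .$$

Consider the log-concave probability measure $\mu_h\propto e^{\ell_n}\Pi_h^\flat$. Under it, $f-\log\int e^f$ has exactly the required posterior law, and $n\int e^f$ is $\mathrm{Gamma}(n,1)$. So the posterior is within $\mathsf W_2$-distance $O(n^{-1/2})$ of $\mu_h$. This error is at most $O(\delta_h)$. It is also absorbed in (13), because $\log d\asymp\log n$ there. The two marginal likelihoods differ by a factor independent of $h$.

Identity (9) holds with
$$\nu=e^{f_0}dx,\qquad r(t)=e^t-1-t-t^2/2,\qquad \varepsilon(u)=\sum_iu(X_i)-n\int u\,d\nu .$$
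Define $\Gamma_h$ by deleting $R$. It is a proper Gaussian measure. In $a_h$ and $B(h)$, the $k=0$ term of the penalty is now omitted. We check the places where the earlier proofs use the model.

**Lemma 2.** The equivalence (7) is immediate, because $\nu$ is comparable to Lebesgue measure. The symbol of $\mathcal P$ changes by $h^{2s}$ at one frequency. Its difference quotients of order $j\le D$ therefore change by $O(h^{2s-j})=O(1)$, and the proof is unchanged.

**Lemma 3.** By $\log y\le y-1$, we have $\log Ee^{\varepsilon(u)}\le n\int(e^u-1-u)\,d\nu$, which gives (10). Also $\varepsilon$ has norm at most $2n$. These are the only facts about the noise that the proof uses.

**Section 6.** Now $S1=1$ and $\varepsilon(1)=0$. Integrating out the constant mode contributes the factor $\sqrt{2\pi/n}$ and replaces $\int u^2d\nu$ by $\operatorname{Var}_\nu u$. Up to this constant, (14) holds with $\lambda_j$ ranging over the eigenvalues of $S$ on the orthogonal complement of the constants.

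These eigenvalues still have the form $\chi_j/(\chi_j+h^{2s})$, where $\chi_j$ now belong to the Matérn operator compressed to that complement. Removing the eigenvalue $1$ does not affect $\sum_j\lambda_j\asymp\sum_j\lambda_j^2\asymp d$ or the bound in Step 3.

Finally,
$$Q=n^{-1}\sum_{i,j}\{K(X_i,X_j)-1\}$$
is a degenerate V-statistic. Hence $EQ=\sum_j\lambda_j$ and $\operatorname{Var}Q\lesssim\iint K^2d\nu\,d\nu+d^2/n\lesssim d$. We also still have $\operatorname{Var}\varepsilon(b)\le B$.

The proofs in Sections 5 and 6 now apply. $\square$
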